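# Inequivalent symplectic forms with the same Seiberg–Witten data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vidussi showed that for every $n$ some homotopy K3 surface carries $n$ inequivalent symplectic forms, distinguished by the positions of their canonical classes among the Seiberg–Witten basic classes. We construct inequivalent forms on homotopy K3 surfaces that no such comparison can distinguish. The invariant is the isotopy class of a link of pseudoholomorphic tori. We also extend Vidussi's theorem from K3 to every simply connected symplectic homeomorphism type with $b^+>1$ and negative signature.

## 1. Introduction

Symplectic forms are assumed to induce the given orientation. Two forms $\omega,\omega'$ on a closed 4-manifold are *equivalent* if $f^*\omega'$ is joined to $\omega$ by a path of symplectic forms, for some diffeomorphism $f$. We write $K_\omega$ for the canonical class and identify $H^2$ with $H_2$.

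**Previous results.** McMullen and Taubes [MT] found the first 4-manifold with inequivalent symplectic forms, and LeBrun [L] gave non-simply connected examples. Smith [S] obtained $n$ forms on simply connected manifolds whose $b_2$ grows with $n$. Vidussi [V] obtained $n$ forms on a homotopy K3 surface, for every $n$. Hamilton [H] gave further simply connected examples. The infinitely many non-homotopic forms on ruled surfaces in [LW] are diffeomorphic, hence equivalent.

To my knowledge, all simply connected examples so far are detected by comparing canonical classes, through their divisibility or through the Seiberg–Witten invariant. I also know of none with $b_2<22$. We remove both limitations.

**Definition.** Let $X$ be closed and simply connected with $b^+>1$. Two symplectic forms $\omega,\omega'$ on $X$ are *SW-indistinguishable* if some orientation-preserving homeomorphism $h$ of $X$ satisfies
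$$h^*[\omega']=[\omega],\qquad h^*K_{\omega'}=K_\omega,\qquad SW_X(h^*\kappa;h^*o)=SW_X(\kappa;o)$$
for all characteristic classes $\kappa$ and homology orientations $o$.

**Theorem A.**

1. *For every $n\ge1$, some smooth manifold homeomorphic to K3 carries $24n$ pairwise inequivalent symplectic forms, which fall into $n$ families of $24$ mutually SW-indistinguishable forms.*
2. *For every $m\ge5$, some smooth manifold homeomorphic to the elliptic surface $E(m)$ carries $m$ pairwise inequivalent, mutually SW-indistinguishable symplectic forms.*

*In both cases, no form in the list is equivalent to the negative of another.*

**Theorem B.** *Let $M$ be a closed simply connected symplectic 4-manifold with $b^+>1$ and negative signature. For every $n$, some smooth manifold homeomorphic to $M$ carries $n$ pairwise inequivalent symplectic forms.*

The smallest case is $3\mathbb{CP}^2\#4\overline{\mathbb{CP}}{}^2$, with $b_2=7$. Signature $-1$ uses the recent preprint [BK]. All other cases, starting with $b_2=8$, use only published results. When $b^+=1$, the canonical class is unique up to sign and diffeomorphism [LL], so the method of Theorem B cannot apply.

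Vidussi also asked whether inequivalent forms can have the same canonical class. As literally posed, this has a short answer.

**Proposition C.** *Some torus bundle over the torus carries two inequivalent symplectic forms, both with canonical class zero.*

These two forms are $\pm\omega$. We do not settle Vidussi's question for simply connected manifolds, because we do not know whether the isometries $h^*$ in Theorem A are induced by diffeomorphisms. Nor do we obtain infinitely many inequivalent forms on one manifold.

**Methods.** We use Fintushel–Stern knot surgery [FS] and vary the signs of the areas of the surgery tori, as in [MT, S]. The relation between holomorphic tori and periodic orbits follows Ionel–Parker [IP]. The compactness argument is the one behind Taubes' curve counts [T3]. The new step is to retain the link formed by the curves and to read off its linking homologically.

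## 2. Trefoil surgery

Let $\zeta=e^{i\pi/3}$, and let $P$ be $\mathbb C/\mathbb Z[\zeta]$ minus a small open round disc about $0$. Define $\varphi:P\to P$ to be multiplication by $\zeta$ outside a round collar of $\partial P$. On the collar set $\varphi(w)=e^{i\rho(|w|)}w$, where $\rho$ is nondecreasing, equals $0$ near $\partial P$, and equals $\pi/3$ near the other end. The mapping torus
$$M_\varphi=P\times\mathbb R/\,(p,y+1)\sim(\varphi(p),y)$$
is the exterior of a trefoil. The curve $\partial P$ is a longitude, and the $y$-circle on the boundary is a meridian.

Let $T\subset Z$ be a torus with a neighbourhood $T^2\times D$ and coordinates $x,y$ on $T^2$. *Trefoil surgery* replaces this neighbourhood by $S^1_x\times M_\varphi$, giving a manifold $X$. Collapsing $M_\varphi$ onto a solid torus gives a homology equivalence $X\to Z$. We use it to identify homology groups and intersection forms.

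Suppose $T$ is $\omega$-symplectic. After an isotopy, $\omega=\pm(a\,dx\wedge dy+\sigma)$ on the given neighbourhood, with $a>0$ and $\sigma$ an area form on $D$. Replace $\sigma$ by a $\varphi$-invariant area form on $P$ with the same boundary germ and total area. This gives a symplectic form $\hat\omega$ on $X$, and
$$[\hat\omega]=[\omega],\qquad K_{\hat\omega}=K_\omega+2[T],\tag{1}$$
where $T$ is oriented by $\omega$. Indeed, the differences $[\hat\omega]-[\omega]$ and $K_{\hat\omega}-K_\omega$ come from the rank-one group $H^2(S^1\times M_\varphi,\partial)$ and are computed on $P$. The smooth manifold $X$ does not depend on $\omega$.

We will use two theorems of Taubes [T1]. If $b^+>1$, then $K_\omega$ is a basic class, and it is the unique basic class whose pairing with $[\omega]$ is maximal.

## 3. The manifolds of Theorem A

Let $\mathbb T=\mathbb R^3/\mathbb Z^3$. Give $\mathbb T\times\mathbb R$ the complex coordinates $x_1+ix_2$, $x_3+it$ and the form $\omega_0=dx_1\wedge dx_2+dx_3\wedge dt$.

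The *cap* $N$ is the minimal resolution of $(\mathbb T\times[-1,1])/\pm1$. It is elliptically fibred over a disc, with two $I_0^*$ fibres, and has a Kähler form equal to $\omega_0$ away from the eight exceptional spheres. It is the complement of a regular fibre neighbourhood in $E(1)$. Hence it is simply connected, and every orientation-preserving diffeomorphism of $\partial N=\mathbb T$ extends over $N$ [GS, §8.3].

Let $S$ be a sphere with $m\ge2$ holes and cylindrical collars. For $m=2$ take a flat cylinder. To each boundary component of $T^2\times S$ attach a *neck* $\mathbb T\times[1,2]$, and then a cap at $t=1$. The result is $Z=E(m)$, with a Kähler form $\omega_0$, complex structure $J_0$ and fibre class $F$.

We use the following fact repeatedly.

> $(*)$ Let $W$ be a compact codimension-zero submanifold of a closed 4-manifold $Y$, with simply connected components. Then $H_2(Y\setminus\operatorname{int}W)\to H_2(Y)$ is injective.

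Indeed $H_3(W,\partial W)=H^1(W)=0$, so $H_2(\partial W)\to H_2(W)$ is injective, and Mayer–Vietoris applies.

In particular $\Lambda=H_2(T^2\times S)$ is a subgroup of $H_2(Z)$. It is generated by the classes of linear tori in the levels $\mathbb T\times\{t\}$ of the necks, and the intersection form vanishes on it.

Choose linear tori $T_1,\dots,T_d$ in distinct interior levels of the necks, with pairwise non-proportional classes $v_1,\dots,v_d$. Near $T_j$, choose coordinates $(x,y,z)$ on $\mathbb T$ by a matrix in $SL_3(\mathbb Z)$ so that $T_j=\{z=0,\ t=t_j\}$. A neighbourhood of this level is $T^2\times B$, where $B=S^1_z\times[t_j-\delta,t_j+\delta]$. Take these neighbourhoods disjoint, and fix concentric round discs $D\Subset D'\Subset B$ about $(0,t_j)$.

Let $X$ be the result of trefoil surgery on all the $T^2\times D$. The region $T^2\times B$ becomes a *slab* $R_j=S^1_x\times M_j$. Here $M_j$ is the mapping torus of $\varphi$, extended by the identity, on $\hat B=(B\setminus D)\cup P$. Each slab is a homology product $\mathbb T\times I$.

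**Lemma 1.** *The two sides of each slab are simply connected, and each $v_j$ is primitive. The manifold $X$ is homeomorphic to $E(m)$, and*
$$SW_X=\pm SW_Z\cdot\prod_j(e^{2v_j}-1+e^{-2v_j}),\qquad SW_Z=\pm(e^F-e^{-F})^{m-2}.\tag{2}$$

*Proof.* Killing the fundamental group of either boundary component of $R_j$ kills $x$, $y$ and $z$. Since $y$ is the meridian, this kills the trefoil group, hence $\partial D$, and hence all of $\pi_1(R_j)$. Similarly, any $m-1$ boundary components normally generate $\pi_1(T^2\times S)$. By van Kampen's theorem, $X$ and both sides of every slab are simply connected. The homeomorphism type follows from Freedman's theorem [F].

Perform the surgeries in each neck in order of decreasing distance from the cap. At each stage, the next torus lies in a boundary collar of a copy of $N$. By the extension property of $N$, it is a regular fibre in a cusp neighbourhood. Its complement is simply connected, because the two outer boundary components normally generate $\pi_1(T^2\times(B\setminus D))$. So its class is primitive, and the knot surgery formula of [FS] applies: $SW$ is multiplied by the Alexander polynomial evaluated at $e^{2v_j}$. ∎

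Call a form $\omega$ on $Z$ *admissible* if $\omega=g^*\omega_0$ for an orientation-preserving diffeomorphism $g$ such that:

- $g$ maps each neck onto a neck, and near each neck it has the form $(u,t)\mapsto(Au,t)$ with $A\in SL_3(\mathbb Z)$;
- $\omega(v_j)\ne0$ and $g_*v_j\ne\pm F$ for all $j$.

An admissible form has constant coefficients on the necks. On $T^2\times B$ we can therefore write
$$\pm\omega=a\,(dx+\lambda)\wedge(dy+\mu)+\sigma,\tag{3}$$
where $a>0$, $\lambda$ and $\mu$ are constant 1-forms on $B$, and $\sigma$ is a positive multiple of $dz\wedge dt$.

Choose functions $p,q$ supported in the interior of $B$, with $dp=\lambda$ and $dq=\mu$ on $D'$. Pull back by $(x,y,b)\mapsto(x-p(b),y-q(b),b)$, which is isotopic to the identity. Then (3) holds with $\lambda,\mu$ closed, zero on $D'$, and unchanged near $\partial B$.

Section 2 now gives a form $\hat\omega$ on $X$. On $R_j$ it is again given by (3), with $\lambda,\mu$ extended by zero. We take the extension of $\sigma$ to be rotationally symmetric on the collar in $P$.

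## 4. The holomorphic tori

A *curve* is a closed pseudoholomorphic curve, possibly reducible or with multiplicities.

**Proposition 2.** *Let $\omega$ be admissible, and let $A_j=\pm v_j$ have positive $\omega$-area. There is an $\hat\omega$-tame $J$ such that, for each $j$, there is exactly one connected $J$-curve $C_j$ in class $A_j$. It is a Fredholm regular torus of the form $T^2\times\{b_*\}\subset R_j$, with $b_*\in D'\setminus D$.*

*Proof.* **Step 1: $J$ on a slab.** Assume the sign in (3) is $+$. Otherwise, carry out this step for $-\omega$ and then replace $J$ by $-J$.

Choose a function $H$ on $\hat B$ such that:

- $H=t$ outside $D'$;
- on $B\setminus\operatorname{int}D$, its only critical point is a nondegenerate saddle $b_*$;
- near $\partial D$ and on the collar in $P$, it is radial and monotone, with nonzero derivative wherever $\rho=0$;
- it is constant on the rest of $P$.

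To obtain $H$, modify $t$ in $D'$ by creating a saddle and an extremum, place the extremum at the centre of $D$ with round level circles, and then replace $D$ by $P$.

For small $\varepsilon>0$, define $V$ by $\iota_V\sigma=\varepsilon\,dH$. Choose the type of the extremum so that $V$ rotates the collar in the same direction as $\varphi$. Both $H$ and $V$ are $\varphi$-invariant.

The plane field $\xi=\ker(dx+\lambda)\cap\ker(dy+\mu)$ is identified by projection with the tangent bundle along $\hat B$. Give it a $\sigma$-positive complex structure $\mathsf j$ that is the standard constant one over $B\setminus D$. Define
$$J\partial_x=\partial_y+V,\qquad J|_\xi=\mathsf j.$$
For $\varepsilon=0$ this is $\hat\omega$-compatible, so it is tame for small $\varepsilon$.

**Step 2: curves in a slab.** The closed form $\eta=\sigma+\varepsilon\,dH\wedge dy$ has kernel the complex line $\langle\partial_x,\partial_y+V\rangle$, and it is positive on $\xi$ for small $\varepsilon$. It is exact, because $H_2(M_j)$ is generated by a boundary torus, on which $\eta$ vanishes. Thus every curve in $R_j$ is tangent to $\ker\eta$. A connected curve is therefore a multiple of $S^1_x\times\gamma$, where $\gamma$ is a closed orbit of $\partial_y+V$.

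By $(*)$, $H_2(R_j)$ injects into $H_2(X)$. If $\gamma$ has period $k$, the class of $S^1_x\times\gamma$ is $kA_j+l[S^1_x\times S^1_z]$. Integrating over $\gamma$ a fixed closed form cohomologous to $dz$ and vanishing on $P$ gives $l/k=O(\varepsilon)$, uniformly in $\gamma$. For small $\varepsilon$, the class is therefore not proportional to any $v_i$ with $i\ne j$.

A curve in class $A_j$ must have multiplicity one and $k=1$. It thus comes from a fixed point of $\varphi\circ\psi$, where $\psi$ is the time-one flow of $V$. There are three invariant regions.

- On $B\setminus D$ we have $\varphi=\mathrm{id}$. Nonconstant periodic orbits of a fixed smooth vector field on a compact surface have periods bounded below. So for small $\varepsilon$ the only fixed point is $b_*$.
- On the collar, each circle is rotated through an angle in $(0,2\pi)$.
- On the rest of $P$, the map is multiplication by $\zeta$. It has no fixed point there, since $1-\zeta$ is a unit.

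Hence $C_j=T^2\times\{b_*\}$ is the only connected curve in $R_j$ in class $A_j$.

**Step 3: regularity.** Near $C_j$ we have $\lambda=\mu=0$. A graph $w(x,y)\in B$ is holomorphic exactly when
$$w_x+\mathsf j\,(w_y-V(w))=0.$$
The linearization is $\partial_x+L$, where $L=\mathsf j(\partial_y-dV_{b_*})$ is self-adjoint and independent of $x$. Since $b_*$ is a saddle, $L$ has no kernel on periodic functions. The identity
$$\|(\partial_x+L)w\|_{L^2}^2=\|\partial_xw\|_{L^2}^2+\|Lw\|_{L^2}^2$$
shows that the normal operator is injective. Its index is zero, so $C_j$ is regular.

**Step 4: $J$ elsewhere.** Outside the necks put $J=g^*J_0$. It remains to define $J$ on finitely many pieces $\mathbb T\times I$ of the necks.

At both ends of such a piece, $J$ has constant coefficients. The complex plane tangent to $\mathbb T$ there either has class $g_*^{-1}F$, or is close to but different from the plane of some $T_j$. Call a rational plane *forbidden* if its class is proportional to some $v_i$. For small $\varepsilon$, neither end has a forbidden complex plane.

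The $\omega$-tame linear complex structures on $\mathbb R^4$ form a connected manifold, and those preserving a given plane have codimension two. We can therefore extend $J$ over $\mathbb T\times I$, with coefficients depending only on $t$, so that no forbidden plane is ever complex.

**Step 5: there are no other curves.** Let $C$ be a connected curve in class $A_j$. On a piece $\mathbb T\times I$, consider
$$\theta=\chi(t)\,(dt\circ J)\wedge dt,$$
where $\chi\ge0$ is supported in the interior of $I$. This form is closed, since its coefficients depend only on $t$. It satisfies
$$\theta(u,Ju)=\chi(t)\big(dt(u)^2+dt(Ju)^2\big).$$
Its class lies in $\Lambda\otimes\mathbb R$, so $\int_C\theta=0$.

Consequently, if $C$ meets the interior of the piece, it lies in one level. It is then a multiple of a linear complex torus, and this is excluded by Step 4.

So $C$ lies in a slab or in a component of the complement of the necks. Such a component fibres holomorphically over a surface with boundary, so $C$ would lie in a fibre. Since $C^2=0$, Zariski's lemma would make $A_j$ proportional to $g_*^{-1}F$. Both classes are primitive, so this contradicts admissibility. Thus $C$ lies in a slab, and $C=C_j$ by Step 2. ∎

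## 5. The link is a deformation invariant

We use the standard transversality, Gromov compactness, adjunction and positivity of intersections theorems; see [W, Chapter 2].

**Proposition 3.** *Let $\Omega_s$, $0\le s\le1$, be a path of symplectic forms on a closed 4-manifold. Let $A_1,\dots,A_d$ be distinct primitive classes with $A_j\cdot A_k=0$ for all $j,k$. Suppose that, for $i=0,1$, there is an $\Omega_i$-tame $J_i$ whose only connected curve in class $A_j$ is an embedded regular torus $C_j^i$, for each $j$. Then a single ambient isotopy carries $C_j^0$ to $C_j^1$ for all $j$.*

*Proof.* Adjunction gives $c_1(A_j)=0$. By compactness and the implicit function theorem, every $J$ near $J_i$ has exactly one genus-one stable map in class $A_j$, and it is close to $C_j^i$. We may therefore replace $J_0,J_1$ by nearby generic structures, and join them by a generic path $J_s$ tamed by $\Omega_s$.

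A simple genus-$g$ curve in this family has index $2(c_1+g-1)\ge-1$. So simple spheres have $c_1\ge1$, and simple tori have $c_1\ge0$.

Consider a genus-one stable map in class $A_j$. Each nonconstant component covers a simple sphere or torus. Since the total $c_1$ is zero, none covers a sphere. There is therefore exactly one nonconstant component, it has genus one, and stability excludes constant components. The map is simple because $A_j$ is primitive, and it is embedded by adjunction.

Thus the parametrized moduli space in class $A_j$ is a compact 1-manifold of embedded tori, with exactly two boundary points. It contains an arc $I_j$ joining them. Let $s_j:I_j\to[0,1]$ be the parameter. Tori in different classes with the same parameter are disjoint, by positivity of intersections.

The maps $s_j$ need not be monotone, so we must synchronize the arcs. Approximate them uniformly by piecewise linear maps $s_j'$. Choose these nonconstant on each linear piece, taking the values $0$ and $1$ only at the endpoints, and with the values at all interior vertices distinct. Then
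$$\{s_1'=\dots=s_d'\}\subset I_1\times\dots\times I_d$$
is a compact 1-manifold with exactly two boundary points. It contains a path joining them.

By compactness, for sufficiently close approximations this path lies in the open set where the $d$ tori are pairwise disjoint. It gives an isotopy of links, which extends to an ambient isotopy. ∎

## 6. Proof of Theorem A

### A linking invariant

Homology in this subsection has rational coefficients. Call a component $C_i$ of the link in Proposition 2 *unlinked* if every linear relation among the classes $[C_j]$, $j\ne i$, that holds in $H_2(X)$ already holds in $H_2(X\setminus C_i)$. Diffeomorphisms of links preserve this property.

Let $\Lambda_i^-,\Lambda_i^+\subset H_2(X)$ be the spans of the classes of the tori on the two sides of $R_i$.

**Lemma 4.** *The torus $C_i$ is unlinked if and only if $\Lambda_i^-\cap\Lambda_i^+\subset\mathbb Qv_i$.*

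*Proof.* Write a relation as $u^-=u^+$, where $u^\pm$ is a combination of tori on the side $X^\pm$ of $R_i$. The slab is a homology product. By Mayer–Vietoris, the classes $u^\pm\in H_2(X^\pm)$ are the images of the copies $w^\pm$ of one class $w\in H_2(\mathbb T)$ on the two boundary components of $R_i$. The classes $w$ that occur are exactly the elements of $\Lambda_i^-\cap\Lambda_i^+$.

Write $w=kv_i+\ell\times[S^1_z]$, with $\ell\in H_1(T^2)$. The class $\ell\times[\partial D]$ bounds in $S^1\times M_\varphi$. Hence, in $H_2(X\setminus C_i)$,
$$w^+-w^-=\pm\,\ell\times[\text{meridian of }C_i].$$
The map $\ell\mapsto\ell\times[\text{meridian}]$ is the boundary map
$$H_1(C_i)\cong H_3(X,X\setminus C_i)\longrightarrow H_2(X\setminus C_i).$$
It is injective because $H_3(X)=0$. So the relation survives exactly when $\ell=0$, that is, when $w\in\mathbb Qv_i$. ∎

The criterion does not depend on the admissible form, so we also call the classes $\pm v_i$ unlinked.

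### Two consequences

Assume that $m=2$, or that $m\ge5$ and no $v_j$ equals $\pm F$. Put $\mathcal V=\{\pm v_1,\dots,\pm v_d\}$.

**Lemma 5.** *Let $\omega,\omega'$ be admissible. Suppose $f$ is a diffeomorphism of $X$ such that $\Omega=\pm f^*\hat\omega'$ is joined to $\hat\omega$ by a path of symplectic forms. Then:*

1. *$f_*$ preserves $\mathcal V$, and also $\{\pm F\}$ if $m\ge5$;*
2. *$\Omega$ and $\hat\omega$ have the same sign on each element of $\mathcal V$;*
3. *$f_*$ preserves the set of unlinked classes.*

*Proof.* By (2), the convex hull of the basic classes is the sum of segments
$$(m-2)[-F,F]+\sum_j[-2v_j,2v_j].$$
Its edge vectors are the $\pm4v_j$, together with $\pm2(m-2)F$ if $m\ge5$. The map $f_*$ preserves this polytope and preserves divisibility. This proves the first assertion.

Let $K$ be the common canonical class, and let $A_j=\pm v_j$ have positive $\hat\omega$-area. By Taubes, $K$ is the unique maximum on the polytope of both $[\hat\omega]$ and $[\Omega]$. As the maximum of $[\hat\omega]$, it equals $\pm(m-2)F+2\sum A_j$. So $K-4A_j$ lies in the polytope, and therefore $\Omega(A_j)>0$. This proves the second assertion.

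Let $J,J'$ be given by Proposition 2. Proposition 3 now applies to $(\hat\omega,J)$ and $(\Omega,\pm f^*J')$. So $f$ is isotopic to a diffeomorphism carrying the link of $J$ to the link of $J'$. This proves the third assertion. ∎

**Lemma 6.** *Let $g$ be an orientation-preserving diffeomorphism of $Z$ with $g_*\mathcal V=\mathcal V$. If $\omega$ and $g^*\omega$ are admissible, then $\hat\omega$ and $\widehat{g^*\omega}$ are SW-indistinguishable.*

*Proof.* By [F], the isometry $g^*$ of $H^2(Z)=H^2(X)$ is induced by a homeomorphism of $X$. It preserves $SW_Z$, including the dependence on homology orientation, because $g$ is smooth. It also preserves the product in (2). Hence it preserves $SW_X$. By (1), it matches the symplectic classes and the canonical classes. ∎

We now choose $\mathcal V$ with many symmetries, and order the tori so that the unlinked classes break those symmetries.

### Part 1

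Take $m=2$. Identify $\Lambda=H_2(\mathbb T)$ with $\mathbb Z^3$ by normal vectors. Every element of $SL_3(\mathbb Z)$ acts linearly on the region between the two caps and extends to a diffeomorphism of $Z$.

Let $\Gamma$ be the group of $48$ signed permutation matrices, and $\Gamma^+$ the subgroup of $24$ with determinant one. Let $\mathcal V$ be the union of the $\Gamma$-orbits of
$$(1,2,3),\qquad(1,0,0),\qquad(k,1,0)\quad(1\le k\le n).$$
Place one torus for each pair $\pm v$ in a single neck. Order them so that the first three classes are $(1,2,3),(-1,2,3),(1,-2,3)$ and the last three are $(0,0,1),(0,1,0),(1,0,0)$.

For $1<i<d$, one side of $R_i$ spans $\mathbb Q^3$, and the other contains a class not proportional to $v_i$. For $i=1$ or $d$, one side contains no tori. By Lemma 4, the unlinked classes are exactly $\pm(1,2,3)$ and $\pm(1,0,0)$.

The planes $v^\perp$, $v\in\mathcal V$, divide $\operatorname{Hom}(\Lambda,\mathbb R)$ into open chambers. They include all reflection planes of $\Gamma$, so $\Gamma$ acts freely on the chambers. The planes $\beta_2=k\beta_1$ cut the fundamental region $0<\beta_1<\beta_2<\beta_3$ into $n$ parts. We can therefore choose primitive integral $\beta^1,\dots,\beta^n$ in chambers belonging to distinct $\Gamma$-orbits.

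The group $SL_3(\mathbb Z)$ is transitive on integral pairs $(\beta,u)$ with $\beta(u)=1$, and each $\beta^k$ admits infinitely many such $u$. So there are diffeomorphisms $g_k$, linear between the caps, such that $\omega_k=g_k^*\omega_0$ restricts to $\beta^k$ on $\Lambda$ and $(g_k)_*^{-1}F\notin\mathcal V$.

The $24n$ forms $\gamma^*\omega_k$, with $\gamma\in\Gamma^+$, are admissible. By Lemma 6, for fixed $k$ the $24$ resulting forms on $X$ are mutually SW-indistinguishable.

Suppose $f$ gives an equivalence between $\widehat{\gamma^*\omega_k}$ and $\pm\widehat{\gamma'^*\omega_l}$. By Lemma 5, $f_*|_\Lambda$ lies in the finite group of linear automorphisms of $\mathcal V$. This group preserves an inner product and contains $\Gamma$, so that inner product is a multiple of the standard one. Hence $f_*|_\Lambda\in\Gamma$.

The two unlinked directions have different lengths, so $f_*(1,2,3)=\pm(1,2,3)$. This forces $f_*|_\Lambda=\pm1$. By the second assertion of Lemma 5, the two forms determine the same chamber up to sign. Thus $k=l$ and $\gamma=\pm\gamma'$. Since $-1\notin\Gamma^+$, we get $\gamma=\gamma'$. ∎

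### Part 2

Let $m\ge5$, and let $G_i$ be the class of $S^1_{x_1}\times S^1_{x_3}$ in the $i$-th neck. The only relation among $F,G_1,\dots,G_m$ is $\sum G_i=0$.

Put $I=\{1,2,4,\dots,2^{m-1}\}$. In the $i$-th neck place tori with classes
$$v_{i,k}=G_i+kF,\qquad k\in I,$$
with $k=2^{i-1}$ nearest the cap. The classes in any $m-1$ necks span all the $v_{i,k}$. By Lemma 4, the unlinked classes are exactly the $\pm v_{i,2^{i-1}}$.

Set $p_1=-(m-1)2^m$ and $p_i=2^m$ for $i>1$. Since $\sum p_i=0$, there is a map $u:S\to\mathbb R/\mathbb Z$ equal to $p_ix_3$ near the $i$-th boundary circle. The shear $x_2\mapsto x_2+u$ extends linearly over the necks, and then over the caps, to a diffeomorphism $g$ fixing the class $F$. The form $\omega=g^*\omega_0$ has $\omega(v_{i,k})=p_i+k$. So it is admissible, and it is negative on $v_{i,k}$ exactly when $i=1$.

Let $\tau_r$ be a diffeomorphism of $Z$ induced by an orientation-preserving diffeomorphism of $S$ that exchanges collars $1$ and $r$ and fixes the others. It permutes the $v_{i,k}$. The admissible form $\omega_r=\tau_r^*\omega$ is negative on $v_{i,k}$ exactly when $i=r$. By Lemma 6, $\hat\omega_1,\dots,\hat\omega_m$ are mutually SW-indistinguishable.

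Suppose $f$ gives an equivalence between $\hat\omega_r$ and $\pm\hat\omega_s$. By Lemma 5, one of $\pm f_*$ fixes $F$; call it $\alpha$. The $2m$ classes $\pm G_i$ are distinct modulo $F$. So for each $i$ we have $\alpha G_i=\epsilon G_{i'}+cF$ with $\epsilon=\pm1$, and $k\mapsto\epsilon(k+c)$ is a bijection of $I$.

The set $I$ has no reflection symmetry, so $\epsilon=1$ and $c=0$. Thus $\alpha v_{i,k}=v_{i',k}$. Since unlinked classes are preserved, $i'=i$. The sign patterns of $\omega_r$ and $\omega_s$ therefore agree up to an overall sign, which forces $r=s$. ∎

## 7. Proof of Theorem B

A *block* in a symplectic 4-manifold $Y$ is an embedded $P\times S^1\times[0,1]$, with $P$ a once-punctured torus, such that:

- the symplectic form on it is a sum of area forms on $P$ and on the annulus;
- $H_1(P;\mathbb R)\otimes[S^1]\to H_2(Y;\mathbb R)$ is injective;
- for $p\in\partial P$, the circle $\{p\}\times S^1\times\{0\}$ is null-homotopic outside the interior of the block.

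**Lemma 7.** *Let $(Y,\omega)$ be closed and simply connected, with $b^+>1$, and suppose it contains a block. Then for every $n$, some manifold homeomorphic to $Y$ carries $n$ inequivalent symplectic forms.*

*Proof.* Let $a,b$ be a basis of $H_1(P)$. For $1\le j\le d$, let $\gamma_j$ be a simple closed curve in class $a+jb$. The tori
$$L_j=\gamma_j\times S^1\times\{j/(d+1)\}$$
are disjoint and Lagrangian. Perform trefoil surgery on all of them, with product framings and with the $S^1$ factor as the $y$-circle. Call the result $X$.

The meridian of each trefoil is null-homotopic in $X$. So each trefoil group dies, and with it the meridian of $L_j$. These meridians normally generate $\pi_1(Y\setminus\bigcup L_j)$. Hence $X$ is simply connected, and it is homeomorphic to $Y$ by [F].

For $s\in\{\frac12,\frac32,\dots,d+\frac12\}$, there is a real cohomology class taking the value $j-s$ on $L_j$ for every $j$. Represent it by a closed form $\eta_s$ that restricts to a nowhere zero form on each $L_j$, as in [G, Lemma 1.6]. For small $\varepsilon>0$, the form $\omega+\varepsilon\eta_s$ is symplectic and makes all the $L_j$ symplectic. By (1), $X$ carries symplectic forms with the $d+1$ distinct canonical classes
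$$K_\omega+2\sum_j\operatorname{sign}(j-s)[L_j].$$

These are basic classes. Orientation-preserving diffeomorphisms permute the finite set of basic classes, so they act on the lattice it generates through a finite group. By Minkowski's lemma, a finite subgroup of $GL_k(\mathbb Z)$ injects into $GL_k(\mathbb Z/3)$. So each orbit has at most $3^{b_2(Y)^2}$ elements. Taking $d+1\ge n\,3^{b_2(Y)^2}$ proves the lemma. ∎

The next lemma is a surface-bundle variant of a construction in [ABBKP].

**Lemma 8.** *Let $Y_0$ be a closed simply connected symplectic 4-manifold. Suppose it contains a symplectic genus-two surface $\Sigma$ of square zero with simply connected complement. Then for each $h\ge1$, some symplectic manifold homeomorphic to $Y_0\#2h(S^2\times S^2)$ contains a block.*

*Proof.* Take a fibred knot of genus $h$, with fibre $Q$ and area-preserving monodromy equal to the identity near $\partial Q$. Choose a map $\Sigma\to S^1$ that is constant near a punctured torus $P\subset\Sigma$ and restricts to a diffeomorphism on a circle $c\subset\Sigma\setminus P$. Pulling back the knot exterior gives a flat $Q$-bundle over $\Sigma$ with boundary $\Sigma\times S^1$.

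Replace a neighbourhood $\Sigma\times D^2$ by this bundle, with the sum of the base and fibre area forms. This gives a symplectic manifold $Y$.

The part of the bundle over $c$ is the knot exterior. Its meridian lies in the simply connected complement of $\Sigma$. So $\pi_1(Q)$ dies without using the part of the bundle over $\operatorname{int}P$. The fundamental group of the bundle is generated by $\pi_1(Q)$ and a boundary section, so $Y$ is simply connected. Euler characteristics give $b_2(Y)=b_2(Y_0)+4h$.

The product tori in $P\times Q$ span $2h$ hyperbolic planes. Represent a basis of $H_2(Y_0)$ by surfaces meeting $\Sigma\times D^2$ in normal discs over $\Sigma\setminus P$, and replace these discs by fibres $Q$. The new surfaces have the same intersection numbers and are orthogonal to the hyperbolic planes. Together these classes span a unimodular sublattice of full rank, hence all of $H_2(Y)$. Freedman's theorem gives the homeomorphism type.

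The product of $P$ with an annulus about a nonseparating curve in $Q$ is a block. ∎

It remains to find a manifold with a block homeomorphic to each $M$ in Theorem B. Recall that $b^+(M)$ is odd.

**Odd intersection form.** Here $M$ is homeomorphic to $(2h+1)\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$, with $h\ge1$ and $k\ge2h+2$.

There is a pair $(Y_0,\Sigma)$ as in Lemma 8 with $Y_0$ homeomorphic to $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$. This is due to Baldridge and Kirk; see [ABBKP, §5]. By [BK], which builds on [AP], there is also such a pair with $Y_0$ homeomorphic to $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$.

Apply Lemma 8 and blow up away from the block. The first pair covers $k\ge2h+3$, and the second covers $k=2h+2$.

**Even intersection form.** By Rokhlin's theorem, the signature is $-16k$ with $k\ge1$. Since $M$ is minimal, $c_1^2(M)\ge0$ by [T2]. Hence $M$ is homeomorphic to $E(2k)\#2h(S^2\times S^2)$ for some $h\ge0$.

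If $h=0$, use the model of Section 3. For a punctured torus $P\subset T^2$, the subset $P\times S^1_{x_3}\times[1,2]$ of a neck is a block.

If $h\ge1$, we need a pair $(Y_0,\Sigma)$ with $Y_0$ homeomorphic to $E(2k)$. Start with the model of K3 in Section 3. The section $x_1=x_2=0$ is a holomorphic sphere of square $-2$, and one of the exceptional spheres in a cap meets it transversely once.

Trefoil surgery along a fibre in the first neck turns the section into a symplectic torus of square $-2$. Smooth its intersection with another fibre in that neck. This gives a symplectic genus-two surface $\Sigma$ of square zero, which still meets the exceptional sphere once. For $k=1$ this manifold is $Y_0$.

For $k>1$, take the Lagrangian torus $\{x_2=\frac12,\ t=\frac32\}$ in the second neck. It is homologically essential and disjoint from $\Sigma$. Perturb the form to make it symplectic. Let $Y_0$ be the symplectic sum along this torus with a fibre of $E(2k-2)$, with the gluing chosen to match spin structures [G].

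The fibre complement in $E(2k-2)$ is simply connected, so $Y_0$ is simply connected. It is spin and has the Euler characteristic and signature of $E(2k)$, so it is homeomorphic to $E(2k)$.

For every $k$, the sphere meeting $\Sigma$ once shows that $Y_0\setminus\Sigma$ is simply connected. Lemmas 8 and 7 complete the proof of Theorem B. ∎

## 8. Proof of Proposition C

Let $U=\begin{pmatrix}1&1\\0&1\end{pmatrix}$, $L=U^T$, and
$$A=ULU^2L^2=\begin{pmatrix}12&5\\7&3\end{pmatrix}.$$
Let $X$ be the product of $S^1_s$ with the mapping torus of $A:T^2\to T^2$, and let $\omega=ds\wedge dt+dx\wedge dy$. The eigenvalues of $A$ are positive, so an eigendirection gives a nowhere zero section of the vertical tangent bundle. Hence $K_\omega=K_{-\omega}=0$.

The two summands of $\omega$ span $H^2(X;\mathbb R)$. So every class of positive square is nonzero on the fibre class $\Phi$, and its sign on $\Phi$ is constant along paths of symplectic forms. To show that $\omega$ and $-\omega$ are inequivalent, it suffices to show that every diffeomorphism $f$ fixes $\Phi$.

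The fibre subgroup $\mathbb Z^2$ is the kernel of $\pi_1(X)\to H_1(X;\mathbb R)$. So $f$ acts on it by a matrix $G\in GL_2(\mathbb Z)$, and $GAG^{-1}=A^{\pm1}$. Since $X$ is aspherical, $f_*\Phi=(\det G)\Phi$.

Conjugating $A$ by the coordinate swap gives $LUL^2U^2$. Conjugating $A^{-1}$ by $\operatorname{diag}(1,-1)$ gives $L^2U^2LU$. If $\det G=-1$, then $A$ is conjugate in $SL_2(\mathbb Z)$ to one of these two words.

By normal forms in $PSL_2(\mathbb Z)=\mathbb Z/2*\mathbb Z/3$, positive words in $U$ and $L$ are conjugate only if they are cyclic permutations of one another. Neither word is a cyclic permutation of $ULU^2L^2$. Hence $\det G=1$. ∎
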